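\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\LL{\mathbb{L}}
\def\OO{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\pp{\mathfrak{p}}
\def\BB{\mathfrak{B}}
\def\SL{\mathrm{SL}}
\def\SU{\mathrm{SU}}
\def\GL{\mathrm{GL}}
\def\Fl{\mathcal{FL}}
\def\tors{\mathrm{tors}}
\def\tr{\mathrm{tr}}
\def\pr{\mathrm{pr}}
\def\HT{\mathrm{HT}}
\def\wh{\widehat}
\def\eps{\varepsilon}

\begin{document}

\title[Torsion growth along exhausting congruence sequences]{Torsion growth for unitary lattices along arbitrary exhausting sequences of congruence subgroups}
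\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bergeron--Venkatesh conjecture on torsion in homology for cocompact arithmetic lattices in products of groups $\SU(a,b)$, in all degrees and along every exhausting sequence of congruence subgroups, normal or not. Outside the middle degree, regulators also grow subexponentially, and Betti numbers over any field grow sublinearly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $\Gamma$ be a cocompact congruence lattice in a semisimple group, and let $M$ be a $\Gamma$-stable lattice in an algebraic representation defined over $\Q$. For a subgroup $\Gamma'$ of finite index, the quantity $\log|H_j(\Gamma',M)_{\tors}|$ is at most a constant times $[\Gamma:\Gamma']$. Bergeron and Venkatesh predicted exactly when this order of growth is attained (\cite{BV} Conjecture 1.3). If the group has discrete series, their conjecture says that
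\begin{equation}\label{E:BV}
\lim_{n\to\infty}\frac{\log|H_j(\Gamma_n,M)_{\tors}|}{[\Gamma:\Gamma_n]}=0
\end{equation}
for all $j$, whenever $(\Gamma_n)$ is a decreasing sequence of congruence subgroups with trivial intersection. L\"uck formulated related conjectures for aspherical manifolds, which also concern Betti numbers over arbitrary fields, cf.\ \cite{Lu}. In that generality the statement over $\F_p$ is false, cf.\ \cite{AOS}.

The known cases of \eqref{E:BV} mostly rely on large amenable subgroups. Ab\'ert, Gelander and Nikolov treated $j=1$ for right-angled lattices in \cite{AGN}. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau treated non-uniform lattices in degrees below the rational rank in \cite{ABFG}. Neither method applies to a cocompact lattice in $\SU(n,1)$. Regulators, which measure the covolume of the free part of cohomology, are known to grow subexponentially in abelian covers by \cite{Le}; for congruence covers they were studied in \cite{BSV}.

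For Shimura varieties there is a second group of results. The vanishing of completed cohomology above the middle degree (\cite{Sch, Sh, HJ}) controls mod $p$ cohomology in towers of $p$-power level. The theorems of Lan--Suh \cite{LS} exclude torsion at large primes for sufficiently regular coefficients. Those of Caraiani--Scholze \cite{CS}, extended in \cite{HL, DHKZ}, exclude torsion at generic Hecke eigensystems. To prove \eqref{E:BV}, however, one has to bound the torsion at all primes $\ell$ together, including the torsion at non-generic eigensystems. One also has to deal with subgroups which are far from being principal. In this paper we do both for unitary groups.

\subsection{Main results and the strategy}
Let $G$ be a simply connected, almost simple, anisotropic group over $\Q$ such that
\[G(\R)=\prod_{i=1}^f\SU(a_i,b_i),\qquad a_i+b_i=r,\qquad d:=\sum_i a_ib_i>0.\]
Its symmetric space $\mathcal{D}$ is a Hermitian domain of complex dimension $d$. Groups defined by division algebras are allowed. Thus, up to commensurability, we cover all compact arithmetic quotients of complex balls and all irreducible compact quotients of products of at least two discs.

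Fix a neat compact open subgroup $K\subset G(\A_f)$ and put $\Gamma=G(\Q)\cap K$. Fix $M$ as above. We call a prime $p$ \emph{split} if $p\geq5$, $p\nmid r$, $K=K_pK^p$, and there is an isomorphism $G_{\Q_p}\simeq\SL_r^f$ taking $K_p$ to $\SL_r(\Z_p)^f$. By Chebotarev's theorem there are infinitely many split primes. If $N$ is a product of powers of split primes, we have the usual subgroups $\Gamma(N)\subset\Gamma_1(N)\subset\Gamma_0(N)$ of elements which are trivial, upper unipotent, or upper triangular modulo $N$. We write $R^j(\Gamma',M)$ for the covolume of $H^j(\Gamma',M)/\tors$ in the space of harmonic cochains, see subsection \ref{S:det}.

\begin{theorem}\label{T:main}
There is a constant $C=C(\Gamma,M)$ with the following property. Let $p\neq q$ be split primes, let $a,b\geq1$, and put $\eps=p^{1-a}+q^{1-b}$. Then every congruence subgroup $\Gamma'\subset\Gamma(p^aq^b)$ satisfies:
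\begin{enumerate}
\item $\log|H_j(\Gamma',M)_{\tors}|\leq C\eps\,[\Gamma:\Gamma']$ for all $j$;
\item $\dim_{\F}H_j(\Gamma',M\otimes\F)\leq C\eps\,[\Gamma:\Gamma']$ for all $j\neq d$ and all fields $\F$;
\item $|\log R^j(\Gamma',M)|\leq C\eps\,[\Gamma:\Gamma']$ for all $j\neq d$.
\end{enumerate}
The same bounds hold for $\Gamma'=\Gamma_0(p^aq^b)$ and $\Gamma'=\Gamma_1(p^aq^b)$, with $\eps=p^{(1-a)/\delta}+q^{(1-b)/\delta}$ and $\delta=fr(r-1)/2$.
\end{theorem}

Nothing is assumed about the shape of $\Gamma'$ inside $\Gamma(p^aq^b)$, either at $p$ and $q$ or at the other primes. Call a sequence of congruence subgroups \emph{exhausting} if each congruence subgroup contains all but finitely many of its terms.

\begin{corollary}\label{C:main}
Let $(\Gamma_n)$ be any exhausting sequence of congruence subgroups of $\Gamma$. Then \eqref{E:BV} holds for all $j$. For $j\neq d$ we have $\log R^j(\Gamma_n,M)=o([\Gamma:\Gamma_n])$. Moreover, uniformly in the field $\F$,
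\[\lim_{n\to\infty}\frac{\dim_\F H_j(\Gamma_n,M\otimes\F)}{[\Gamma:\Gamma_n]}=\begin{cases}(-1)^d\chi(\Gamma)\,\mathrm{rank}\,M& j=d,\\0&j\neq d.\end{cases}\]
\end{corollary}

A decreasing sequence is exhausting exactly when the closures of its terms in $G(\A_f)$ have trivial intersection. This is stronger than the hypothesis $\bigcap\Gamma_n=\{1\}$ of \cite{BV}. Theorem \ref{T:main} covers many sequences which are not exhausting, but not all of them. For example, for subgroups of $\Gamma(p^a)$ alone we bound only the torsion prime to $p$. The conjecture for the remaining sequences is not proved here.

The geometric input is a vanishing theorem which holds for every $\ell\neq p$. For $K'\subset K$ open, put $X_{K'}=G(\Q)\backslash\mathcal{D}\times G(\A_f)/K'$.

\begin{theorem}\label{T:whittaker}
Let $p$ be split, $\ell\neq p$ and $i\neq d$. Then all Whittaker coinvariants of the $G(\Q_p)$-representation $\varinjlim_{K'}H^i(X_{K'},\overline{\F}_\ell)$ vanish.
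\end{theorem}

Let us explain the proofs. Following Rodier \cite{Ro}, we approximate Whittaker coinvariants by the cohomology of rank one local systems at level $p^m$, attached to a regular nilpotent element $\xi$. The geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC1, RC2} turns $\xi$ into a one-form at infinite level. Where this form is non-zero, the local systems are acyclic on small discs, and so contribute nothing. The zeros of the form make up one fiber of the Hodge--Tate period map, which lies in an affinoid by Scholze's theorem. Artin vanishing then gives Theorem \ref{T:whittaker}. This is a $p$-adic relative of the generic vanishing argument of Green--Lazarsfeld \cite{GL}. The use of Kummer sheaves on discs as oscillating phases goes back to Ramero \cite{Ra}.

The level $m$ needed in this argument depends on the level away from $p$, so it gives no uniform bound by itself. Uniformity comes from the action of $G(\Q_p)$. We combine the mirabolic analysis of Bernstein--Zelevinsky \cite{BZ} with the orbit method, and show that all types of a representation without Whittaker coinvariants lie within a \emph{bounded} distance of one hypersurface in the dual of the Lie algebra. This hypersurface does not depend on $\ell$. Its neighborhood has small density in every large ball, wherever the ball is centered, and this is why arbitrary subgroups can be handled. We obtain an idempotent over $\Z[1/p]$ which splits off almost all of the cochain complex of $\Gamma'$, and whose image has no torsion in its cohomology. A determinant estimate bounds the rest.

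\subsection{Overview of the paper}
Section 2 contains the representation theory and a counting lemma. In section 3 we study Kummer sheaves on discs and prove Theorem \ref{T:whittaker}. In section 4 we pass to finite level and prove Theorem \ref{T:main} and Corollary \ref{C:main}.

\section{Some preliminaries on smooth representations}
In this section $p\geq5$ is a prime not dividing $r$, and $k=\overline{\F}_\ell$ with $\ell\neq p$. We identify the $p$-power roots of unity in $k$ with those in $\C$. The irreducible smooth representations of a pro-$p$ group over $k$ and over $\C$ then correspond, compatibly with restriction, and characters are understood as Brauer characters. We fix a character $\psi_0$ of $\Q_p$ with kernel $\Z_p$.

\subsection{A brief review of the orbit method}
Put $\mathcal{G}=\SL_r(\Q_p)^f$, viewed as a group of block diagonal matrices. Let $\g$ be its Lie algebra and $\g_0=\mathfrak{sl}_r(\Z_p)^f$. Let $J_0=\SL_r(\Z_p)^f$, and for $m\geq1$ let $J_m=\exp(p^m\g_0)$ be the kernel of reduction modulo $p^m$. The trace form is perfect on $\g_0$. Hence the characters of $p\g_0$ are the functions $X\mapsto\psi_0(\tr(\xi X))$, for $\xi\in\g/p^{-1}\g_0$.

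\begin{theorem}[\cite{Ho}, \cite{BS}]\label{T:orbit}
Let $L=\exp(\mathfrak{l})$ be a uniform pro-$p$ group, with $p\geq5$. There is a bijection $\sigma\mapsto O_\sigma$ from the irreducible smooth representations of $L$ to the $L$-orbits of characters of $\mathfrak{l}$, such that
\[\tr\,\sigma(\exp X)=|O_\sigma|^{-1/2}\sum_{\xi\in O_\sigma}\xi(X).\]
\end{theorem}

Let $v$ be the row vector $(0,\dots,0,1)$. Let $P_r\subset\SL_r(\Q_p)$ be the group of matrices with last row $v$, and let $P=P_r^f$. Write $\pp$ for its Lie algebra and $\pp_0=\pp\cap\g_0$. We will apply the theorem to $J_1$ and to $P\cap J_1=\exp(p\pp_0)$.

For $\xi=(\xi_1,\dots,\xi_f)\in\g$ put
\[Q(\xi)=\prod_{i=1}^f\det\big(v;\,v\xi_i;\,\dots;\,v\xi_i^{r-1}\big),\]
where we list the rows of each matrix. This is a non-zero homogeneous polynomial of degree $\delta=fr(r-1)/2$ with integer coefficients. It is invariant under conjugation by $P$. In each factor, the annihilator of $\pp$ consists of matrices $c+uv$, with $c$ a scalar and $u$ a column vector. Adding such a matrix to $\xi_i$ changes each $v\xi_i^j$ by a combination of the earlier rows. Therefore $Q(\xi)$ depends only on the linear form which $\xi$ defines on $\pp$.

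\begin{definition}\label{D:B}
Let $\BB\subset\g/p^{-1}\g_0$ be the set of classes all of whose $J_0$-conjugates have a representative $\xi\in\g$ with $Q(\xi)=0$.
\end{definition}

The set $\BB$ is stable under $J_0$ and under multiplication by $\Z_p^\times$. In particular $\BB=-\BB$.

\begin{lemma}\label{L:idempotent}
For $n\geq1$, the sum of the central idempotents of the irreducible representations $\sigma$ of $J_1/J_n$ with $O_\sigma\not\subset\BB$ lies in $\Z[1/p][J_1/J_n]$. It is invariant under conjugation by $J_0$ and under inversion.
\end{lemma}
\begin{proof}
By Theorem \ref{T:orbit}, the coefficient of $\exp X$ is $[J_1:J_n]^{-1}\sum\xi(-X)$, where $\xi$ runs over the classes in $p^{-n}\g_0/p^{-1}\g_0$ outside $\BB$. The sum is an algebraic integer. It is rational because $\BB$ is stable under $\Z_p^\times$. The invariance properties follow from those of $\BB$.
\end{proof}

These idempotents are compatible as $n$ varies. They define a projector $e_p$ on every smooth $\Z[1/p][J_1]$-module. It does not depend on $\ell$.

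\subsection{Representations without Whittaker coinvariants}
Let $N\subset\mathcal{G}$ be the upper unipotent subgroup. A \emph{generic} character of $N$ is one of the form $n\mapsto\psi_0(\tr(\xi n))$, where each $\xi_i$ has non-zero entries at all places just below the diagonal and zeros elsewhere. We call a smooth $k$-representation $\Pi$ of $\mathcal{G}$ \emph{degenerate} if the coinvariants $\Pi_{N,\psi}$ vanish for all generic $\psi$. This is the condition in Theorem \ref{T:whittaker}. No finiteness assumption is made on $\Pi$.

For $1\leq j\leq r-1$, let $U_j\subset P_r$ be the group of upper unipotent matrices whose off-diagonal entries vanish outside the last $j$ columns. For $c\in\Q_p^{r-1}$ it has the character $\psi_c(u)=\psi_0(\sum_ic_iu_{i,i+1})$. The next lemma is a form of the filtration by derivatives in \cite{BZ}.

\begin{lemma}\label{L:BZ}
Let $w\neq0$ be a vector in a smooth $k$-representation $\Pi$ of $P_r$. Then there are $g\in P_r$, $j$ and $c$ such that $gw$ has non-zero image in $\Pi_{U_j,\psi_c}$, and one of the following holds:
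\begin{enumerate}
\item[(i)] $c_{r-j}=0$;
\item[(ii)] $j=r-1$ and all $c_i$ are non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $U_1\simeq\Q_p^{r-1}$ is an increasing union of abelian pro-$p$ groups. Choose successively compatible characters of these groups for which $w$ has a non-zero component. We obtain a row vector $\lambda$ such that $w$ has non-zero image in the coinvariants for $u\mapsto\psi_0(\lambda u)$. If $\lambda=0$, then (i) holds with $j=1$. If $\lambda\neq0$ and $r=2$, then (ii) holds. Otherwise, after translating $w$ by an element of $\SL_{r-1}(\Q_p)$, we may assume that $\lambda=(0,\dots,0,1)$. The coinvariants are then a smooth representation of $P_{r-1}$, and we conclude by induction on $r$.
\end{proof}

\begin{proposition}\label{P:types}
Let $\Pi$ be a degenerate representation of $\mathcal{G}$. If an irreducible representation $\sigma$ of $J_1$ occurs in $\Pi$, then $O_\sigma\subset\BB$.
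\end{proposition}
\begin{proof}
Let $\tau\subset\Pi$ be an irreducible representation of $P\cap J_1$, and let $0\neq w\in\tau$. Apply Lemma \ref{L:BZ} to the $f$ factors of $P$ in turn, passing to the coinvariants each time. Case (ii) cannot occur for every factor, since $\Pi$ is degenerate. So there are $g\in P$, a subgroup $U=U_j$ of one factor, and $c$ with $c_{r-j}=0$, such that $gw$ has non-zero image in $\Pi_{U,\psi_c}$.

Let $\mathfrak{u}$ be the Lie algebra of $g^{-1}Ug$, and let $\eta$ be the linear form on $\mathfrak{u}$ given by $\eta(g^{-1}Xg)=\sum c_iX_{i,i+1}$. We claim that every linear form on $\pp$ extending $\eta$ satisfies $Q=0$. As $Q$ is $P$-invariant, we may check this for $g=1$. In the relevant factor, the form is then given by a matrix whose last $j$ rows vanish in the first $r-j$ columns. Right multiplication by this matrix preserves a $j$-dimensional space of row vectors containing $v$. Since $j<r$, the claim follows.

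The lattice $\mathfrak{j}=\mathfrak{u}\cap p\pp_0$ is saturated in $p\pp_0$, and $\exp(\mathfrak{j})=g^{-1}Ug\cap J_1$. By the choice of $g$, the restriction of $\tau$ to $\exp(\mathfrak{j})$ contains the character $\exp X\mapsto\psi_0(\eta(X))$. Integrating the formula of Theorem \ref{T:orbit} over $\mathfrak{j}$, we see that some element of $O_\tau$ agrees with $\psi_0\circ\eta$ on $\mathfrak{j}$. Write this element as $\psi_0\circ\eta'$, with $\eta'$ a linear form on $\pp$. Then $\eta'-\eta$ is $\Z_p$-valued on $\mathfrak{j}$. By saturation it extends to a $\Z_p$-valued form on $p\pp_0$, which we may subtract from $\eta'$. Thus we may assume that $\eta'$ extends $\eta$, so that $Q(\eta')=0$. By $P$-invariance, every element of $O_\tau$ is represented by a linear form on $\pp$ with $Q=0$.

Now let $\xi\in O_\sigma$. By the character formula, its restriction to $p\pp_0$ lies in $O_\tau$ for some constituent $\tau$ of $\sigma|_{P\cap J_1}$. Since $p\pp_0$ is saturated in $p\g_0$, we can adjust a representative of $\xi$ in $\g$ so that its restriction to $\pp$ is a form with $Q=0$. Finally, the set of $\sigma$ occurring in $\Pi$ is stable under $J_0$, so the same applies to all $J_0$-conjugates of $\xi$.
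\end{proof}

\subsection{Two useful lemmas}
If $\xi\in\g_0$, then
\begin{equation}\label{E:kappa}
\kappa_m\colon J_m\longrightarrow\Z/p^m,\qquad g\longmapsto p^{-m}\tr(\xi(g-1))
\end{equation}
is a homomorphism which is trivial on $J_{2m}$. Put $\chi_m(g)=\psi_0(p^{-m}\kappa_m(g))$. The following is the easy half of Rodier's approximation \cite{Ro}.

\begin{lemma}\label{L:rodier}
Let $\Pi$ be a smooth $k$-representation of $\mathcal{G}$. Suppose that for every regular nilpotent $\xi\in\g_0$, the eigenspace $\Pi^{J_m,\chi_m}$ vanishes for infinitely many $m$. Then $\Pi$ is degenerate.
\end{lemma}
\begin{proof}
Let $t\in\mathcal{G}$ be equal to $\mathrm{diag}(p^{r-1},p^{r-3},\dots,p^{1-r})$ in each factor. Let $\psi(n)=\psi_0(\tr(\xi n))$ be a generic character. After conjugating by a power of $t$, we may assume that $\xi\in\g_0$. The group $J'=t^{-m}J_mt^m$ has the character $\chi'(g)=\chi_m(t^mgt^{-m})=\psi_0(\tr(\xi g))$. We have $J'=(J'\cap N)(J'\cap B^-)$, where $B^-$ is the lower triangular subgroup. The character $\chi'$ equals $\psi$ on the first factor and is trivial on the second.

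A given $w\in\Pi$ is fixed by $J'\cap B^-$ when $m$ is large. With probability Haar measures we then have
\[\int_{J'\cap N}\psi(n)^{-1}nw\,dn=\int_{J'}\chi'(g)^{-1}gw\,dg\in t^{-m}\Pi^{J_m,\chi_m}.\]
The left hand side has the same image as $w$ in $\Pi_{N,\psi}$, and it vanishes for a suitable $m$.
\end{proof}

The second lemma is a special case of a theorem of Oesterl\'e. It matters for us that the bound does not involve the size of the coefficients.

\begin{lemma}[\cite{Oe}]\label{L:count}
Let $F\in\Q_p[Y_1,\dots,Y_n]$ be non-zero, of degree at most $\delta$. For $h\geq0$, at most $\delta p^{h(n-1)}$ classes in $(\Z/p^h)^n$ contain a zero of $F$ in $\Z_p^n$.
\end{lemma}
\begin{proof}
Scale $F$ so that it has integral coefficients and non-zero reduction $\overline{F}$. We prove the bound with $\deg\overline{F}$ in place of $\delta$, by induction on $h$. For $h=0$ it says that $\overline{F}$ is not constant if $F$ has a zero. For $x\in\Z_p^n$, let $m_x$ be the order of vanishing of $\overline{F}$ at the reduction of $x$. The coefficients of $F(x+pY)$ in degree $j$ have valuation at least $j$, with equality for some coefficient in degree $m_x$. After scaling, its reduction therefore has degree at most $m_x$. Finally $\sum_{x\bmod p}m_x\leq p^{n-1}\deg\overline{F}$, by the Schwartz--Zippel lemma with multiplicities (\cite{DKSS}). This gives the induction step.
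\end{proof}

\section{Whittaker coinvariants of compact unitary Shimura varieties}
We keep the notation of section 2. Rigid spaces are viewed as adic spaces over $\C_p$, and their cohomology is \'etale cohomology. We fix an isomorphism $\C\simeq\C_p$ and a compatible system of $p$-power roots of unity, and we omit Tate twists. We write $B_s$ for the closed disc $\{|t|\leq|p|^s\}$.

We will use two facts about a projection $\pr\colon S\times B_s\to S$. The stalk of $R^i\pr_*\mathcal{F}$ at a geometric point is the cohomology of the disc over that point (\cite{Hu} Proposition 2.6.1). If $\mathcal{F}$ is locally constant, then $R^i\pr_*\mathcal{F}$ is overconvergent, so its vanishing can be tested at points of rank one (\cite{Hu} 8.2).

\subsection{Kummer sheaves on discs}
Let $C'$ be a complete algebraically closed extension of $\C_p$.

\begin{lemma}\label{L:disc}
\begin{enumerate}
\item Every $\Z/p^m$-torsor on $B_{0,C'}$ is the torsor of $p^m$-th roots of a polynomial $F=1+\sum_{i\geq1}a_it^i$ with all $|a_i|<1$. It becomes trivial on $B_{m+2,C'}$.
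\item Suppose in addition that $|a_1|\geq|p|^m$ and that $|a_1|>|a_i|$ for $i\geq2$. Let $\mathcal{L}$ be the $k$-local system attached to this torsor and to a faithful character of $\Z/p^m$. Then $H^*(B_{0,C'},\mathcal{L})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $C'\langle t\rangle$ is principal, and its units are constant multiples of series $1+\sum a_it^i$ with $|a_i|<1$. Every element of $1+p^{m+2}\OO_{C'}\langle t\rangle$ is a $p^m$-th power. Both assertions now follow from Kummer theory.

(2) The map $F$ is an isomorphism onto the disc $|y-1|\leq|a_1|$. The torsor is therefore $\{w:|w^{p^m}-1|\leq|a_1|\}$. If $\rho$ is the distance from $w$ to $\mu_{p^m}$, then
\[|w^{p^m}-1|=\prod_{\zeta\in\mu_{p^m}}\max(\rho,|\zeta-1|).\]
This is a strictly increasing function of $\rho$. Its value at $\rho=|\zeta_p-1|$ is $|p|^{m+1/(p-1)}$, which is less than $|a_1|$. Hence the torsor is a disjoint union of closed discs, each of which is stable under $\mu_p$. A closed disc has no higher cohomology with coefficients in $k$. So $\mu_p$ acts trivially on the cohomology of the torsor, and no faithful character occurs in it.
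\end{proof}

\subsection{The geometric Sen operator}
We recall what we need from \cite{RC1} Theorems 1.0.3 and 1.0.4. Let $V$ be a smooth rigid space, and let $\wh\OO$ be the completed structure sheaf on its pro-\'etale site. Suppose that an $\wh\OO$-module $\mathcal{F}$ has a $p$-adically complete $\wh\OO^+$-lattice which is, \'etale locally, free modulo $p$, possibly of infinite rank. Then $\mathcal{F}$ has an $\wh\OO$-linear Sen operator $\mathcal{F}\to\mathcal{F}\otimes\Omega^1_V$, functorial in $\mathcal{F}$ and in $V$. This applies to $\LL\otimes\wh\OO$ for any $\Z_p$-local system $\LL$.

If $V_\infty\to V$ is a pro-\'etale torsor under a compact $p$-adic Lie group with Lie algebra $\g$, there is a section $\theta$ of $\g\otimes\Omega^1_V\otimes\wh\OO$ over $V_\infty$ which induces the Sen operators of all the associated local systems. It is functorial in $V$ and in the group. For the Kummer $\Z_p$-torsor on the unit torus with coordinate $T$, the construction gives $\theta=u\,dT/T$. Here $u\in\C_p^\times$ depends only on normalizations.

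We need an integral comparison between $\theta$ and Kummer theory. For a local system on $B_0$, we write $\theta_0$ for the Sen operator at the origin, evaluated on $d/dt$.

\begin{lemma}\label{L:sen}
There is a constant $c$ with the following property. Let $m\geq1$, and let $\rho\colon\pi_1(B_0,0)\to\GL_n(\Z_p)$ be a continuous representation which is trivial modulo $p^m$. Let $\xi\in M_n(\Z_p)$, and suppose that the $\Z/p^m$-torsor given by $p^{-m}\tr(\xi(\rho-1))$ is the Kummer torsor of a unit $F$. Then
\[p^{-m}\tr(\xi\theta_0)\equiv u\,F'(0)/F(0)\pmod{p^{m-c}}.\]
\end{lemma}
\begin{proof}
\emph{Step 1.} There is $c_0$ such that $p^{c_0}\theta_0$ preserves $\LL_0\otimes\OO_{\C_p}$, for every $\Z_p$-local system $\LL$ on $B_0$ which is trivial modulo $p$.

Otherwise we can find such local systems $\LL_i$, $i\geq1$, and vectors $x_i\in\LL_{i,0}$ for which $p^{2i}\theta_0x_i$ is not integral. Let $\mathcal{F}^+$ be the completed direct sum of the $\LL_i\otimes\wh\OO^+$. It is free modulo $p$, so $\mathcal{F}^+[1/p]$ has a Sen operator. On a pro-finite \'etale cover trivializing all the $\LL_i$, we have the section $x=\sum p^ix_i$ of $\mathcal{F}^+$. This cover is quasi-compact, so the Sen operator takes $x$ into $p^{-c'}\mathcal{F}^+dt$ for some $c'$. By functoriality for the projections to the summands, $p^{i+c'}\theta_0x_i$ is integral for all $i$. This is a contradiction.

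\emph{Step 2.} Let $\LL$ and $\LL'$ be trivial modulo $p$, and let $\varphi\colon\LL'_0\to\LL_0$ be a $\Z_p$-linear map which is $\pi_1$-equivariant modulo $p^j$, with $j\geq1$. Then $\theta_0\varphi\equiv\varphi\theta_0$ modulo $p^{j-1-c_0}$.

Indeed, consider the lattice $\{(x',x)\in\LL_0'\oplus\LL_0:x\equiv\varphi x'\bmod p^{j-1}\}$. For an element of it and $g\in\pi_1$ we have
\[(g-1)x-\varphi(g-1)x'=(g-1)(x-\varphi x')+(g\varphi-\varphi g)x'\in p^j\LL_0.\]
So this lattice is $\pi_1$-stable and trivial modulo $p$. Now apply Step 1 to its elements $(x',\varphi x')$.

\emph{Step 3.} By Lemma \ref{L:disc}, there are units $F_{ab}$ whose Kummer cocycles form a homomorphism $\kappa\colon\pi_1\to M_n(\Z_p)$ with $\rho\equiv1+p^m\kappa$ modulo $p^{2m}$. Let $\LL$ be given by $\rho$, and let $\LL'$ be given by the action $g(y,z)=(y+p\kappa(g)z,z)$ on $\Z_p^n\oplus\Z_p^n$. On $\LL'$ we have $\theta_0(y,z)=(p\lambda z,0)$, where $\lambda_{ab}=uF_{ab}'(0)/F_{ab}(0)$. The map $\varphi(y,z)=z+p^{m-1}y$ is equivariant modulo $p^{2m-1}$. Step 2, applied to the vectors $(0,z)$, shows that on $\LL$
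\[\theta_0\equiv p^m\lambda\pmod{p^{2m-2-c_0}}.\]
Finally, $F$ differs from $\prod F_{ab}^{n_{ab}}$ by the $p^m$-th power of a unit, where the $n_{ab}$ are integers congruent to $\xi_{ba}$ modulo $p^m$. The logarithmic derivative of a unit on $B_0$ is integral, so the lemma follows.
\end{proof}

\subsection{Acyclicity away from the zeros}
Let $V$ be a smooth affinoid, $m_0\geq1$, and $V_\infty\to V$ a $J_{m_0}$-torsor. Put $V_m=V_\infty/J_m$. Fix $\xi\in\g_0$, and let $\theta(\xi)=\tr(\xi\theta)$, a section of $\Omega^1_V\otimes\wh\OO$ over $V_\infty$. The homomorphism \eqref{E:kappa} defines a $\Z/p^m$-torsor $T_m$ on $V_m$. We write $\mathcal{L}_m$ for the $k$-local system attached to $T_m$ and to any faithful character.

\begin{proposition}\label{P:acyclic}
Suppose that there is a vector field $\partial$ on $V$ such that $\langle\theta(\xi),\partial\rangle$ has no zero on $V_\infty$. Then $H^*(V_m,\mathcal{L}_m)=0$ for $m=2^jm_0$ and all large $j$.
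\end{proposition}
\begin{proof}
For a large integer $s_0$, the series $\exp(t\partial)$ converges and defines a flow $\Phi\colon V\times B_{s_0}\to V$. It satisfies $\Phi(x,0)=x$, and its derivative at $t=0$ is $\partial$.

\emph{Lifting the flow.} For $m=2^jm_0$ put $s(m)=s_0+m-m_0+2j$. We claim that $\Phi$ lifts to a map
\[\Phi_m\colon V_m\times B_{s(m)}\longrightarrow V_m\quad\text{with }\Phi_m(x,0)=x.\]
Suppose that $\Phi_m$ has been constructed. Pull back the torsor $V_{2m}\to V_m$ to $V_{2m}\times B_{s(m)}$ by means of $\Phi_m$. Its group $J_m/J_{2m}$ is a product of copies of $\Z/p^m$, and it has a tautological section over $V_{2m}\times\{0\}$. Since $s(2m)=s(m)+m+2$, Lemma \ref{L:disc} (1) shows that it is trivial on every geometric fiber of $V_{2m}\times B_{s(2m)}\to V_{2m}$. (This includes points of higher rank, as finite \'etale covers of an affinoid depend only on its ring of functions.) By the Leray spectral sequence, the torsor comes from $V_{2m}$. The tautological section therefore extends, and this gives $\Phi_{2m}$.

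\emph{The linear term.} Put $s=s(m)$ and use the coordinate $z=t/p^s$ on $B_s$. Let $x$ be a geometric point of $V_m$ of rank one. On the disc over $x$, the torsor $\Phi_m^*T_m$ is given by a polynomial $F=1+\sum a_iz^i$ with $|a_i|<1$. We claim that for large $m$
\begin{equation}\label{E:linear}
|a_1|\geq|p|^h,
\end{equation}
where $h=O(\log m)$ is a positive integer which does not depend on $x$.

Since $V_\infty$ is quasi-compact, $|\langle\theta(\xi),\partial\rangle|\geq|p|^{e}$ on $V_\infty$ for some $e$. Suppose first that $x$ is a classical point, and lift it to $\tilde x\in V_\infty$. Pull back the $J_m$-torsor $V_\infty\to V_m$ to the disc over $x$. Lemma \ref{L:sen} and the functoriality of $\theta$ give
\[ua_1\equiv p^{s-m}\langle\theta(\xi),\partial\rangle(\tilde x)\pmod{p^{m-c}}.\]
The right hand side has valuation at most $s-m+e=O(\log m)$. This proves \eqref{E:linear} at classical points, for any choice of $F$.

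For general $x$, we may change the $a_i$ by multiples of $p^{m+2}$ without affecting the torsor or \eqref{E:linear}. So we may assume that they are functions, of absolute value less than $1$, on an affinoid \'etale neighborhood $S$ of $x$. By the description of the stalk of $R^1\pr_*\Z/p^m$, after shrinking $S$ the polynomial $F$ defines $\Phi_m^*T_m$ on all of $S\times B_s$. Then \eqref{E:linear} holds at every classical point of $S$. Hence $a_1$ is invertible and $p^h/a_1$ is power-bounded, so \eqref{E:linear} holds at $x$.

\emph{Conclusion.} Restrict to $B_{s+h}$, with coordinate $z/p^h$. The linear coefficient of $F$ now has absolute value at least $|p|^{2h}$, and all higher coefficients have absolute value less than $|p|^{2h}$. For large $m$ we have $2h\leq m$, so Lemma \ref{L:disc} (2) applies at every $x$. Therefore $R\pr_*\Phi_m^*\mathcal{L}_m=0$ for the projection $V_m\times B_{s+h}\to V_m$, and
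\[H^*(V_m\times B_{s+h},\Phi_m^*\mathcal{L}_m)=0.\]
The identity of $H^*(V_m,\mathcal{L}_m)$ factors through this group, because $\Phi_m(x,0)=x$.
\end{proof}

\subsection{The Hodge--Tate period map}
We return to the group $G$ of the introduction and fix a split prime $p$, so that $G(\Q_p)=\mathcal{G}$. As in \cite{Sh} 3.3--3.4, we obtain a period map on our connected tower from an auxiliary datum of Hodge type.

Since $G$ is simply connected of type A, \cite{D} Proposition 2.3.10 gives a Shimura datum of Hodge type, with group $H$ say, such that $H^{der}=G$ and $\mathcal{D}$ is a component of its domain. Fix a symplectic embedding. Let $K_H^p\subset H(\A_f^p)$ be a sufficiently small compact open subgroup, and put $K'^p=K_H^p\cap G(\A_f^p)$. Such groups $K'^p$ form a neighborhood basis of the identity. Let $X_m$ be the adic space over $\C_p$ attached to the smooth projective variety $X_{J_mK'^p}$, and let $X_\infty=\varprojlim X_m$ in the pro-\'etale site. The tower $(X_m)$ maps equivariantly to the tower of Shimura varieties for $H$, by finite \'etale maps onto components. It also maps to the Siegel tower by finite maps.

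The Hodge--Tate filtration defines a map $\pi_{\HT}$ from $X_\infty$ to a flag variety $\Fl$ of $G_{\C_p}$. It is compatible with the period map to the Lagrangian Grassmannian in the Siegel case, cf.\ \cite{CS} Theorem 2.1.3. For $y\in\Fl$, let $\mathfrak{q}_y$ be the corresponding parabolic subalgebra and $\mathfrak{n}_y$ its nilradical. We use the following two results.
\begin{enumerate}
\item[(a)] (\cite{RC2} Theorem 1.1.4.) At a point $x$ of $X_\infty$, the Sen operator $\theta$ maps the tangent space isomorphically onto $\mathfrak{n}_{\pi_{\HT}(x)}$.
\item[(b)] (\cite{Sch} Theorems III.3.18 and IV.1.1.) Every point of $\Fl$ has an open neighborhood whose preimage in $X_\infty$ is the preimage of an open affinoid of some $X_m$.
\end{enumerate}
In the references, (a) is stated for the tower of $H$; it passes to ours by the functoriality of $\theta$. Assertion (b) is stated for the standard affinoid cover of the Lagrangian Grassmannian; it passes to our tower because the preimage of an affinoid under a finite map is affinoid.

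\begin{proposition}\label{P:global}
Let $\xi\in\g_0$ be regular nilpotent. For infinitely many $m$, we have $H^i(X_m,\mathcal{L}_m)=0$ for all $i\neq d$ and all faithful characters of $\Z/p^m$.
\end{proposition}
\begin{proof}
The annihilator of $\mathfrak{n}_y$ under the trace form is $\mathfrak{q}_y$. By (a), the form $\theta(\xi)$ vanishes at $x$ if and only if $\xi\in\mathfrak{q}_{\pi_{\HT}(x)}$. A regular nilpotent matrix preserves exactly one subspace of each dimension. So the zeros of $\theta(\xi)$ form a single fiber of $\pi_{\HT}$. By (b), they lie in the preimage $U_\infty$ of an affinoid $U$ at finite level.

Each point outside $U_\infty$ lies over an affinoid $V$ at finite level which satisfies the hypothesis of Proposition \ref{P:acyclic}. The complement of $U_\infty$ is closed in $X_\infty$, hence quasi-compact. For some $m_0$ we therefore get a finite affinoid cover
\[X_{m_0}=U\cup V^{(1)}\cup\dots\cup V^{(n)}\]
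in which all the $V^{(j)}$ satisfy that hypothesis. Any intersection of members of this cover which involves some $V^{(j)}$ is again an affinoid satisfying it. For $m=2^jm_0$ with $j$ large, $\mathcal{L}_m$ is acyclic over all these intersections. The \v{C}ech spectral sequence then gives
\[H^i(X_m,\mathcal{L}_m)\simeq H^i(U_m,\mathcal{L}_m).\]
The right hand side vanishes for $i>d$. This is Artin vanishing for affinoids over $\C_p$, with locally constant torsion coefficients prime to $p$ (\cite{BM} Theorem 7.3, see also \cite{Ha}). The dual of $\mathcal{L}_m$ is also attached to a faithful character, so Poincar\'e duality gives the vanishing for $i<d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:whittaker}]
Coinvariants commute with direct limits. By the comparison theorems for \'etale cohomology, it is therefore enough to treat the smooth $\mathcal{G}$-representation $\Pi=\varinjlim_mH^i(X_m,k)$, with $K'^p$ fixed as above. As $J_m$ is a pro-$p$ group and $\ell\neq p$, we have $\Pi^{J_m,\chi_m}=H^i(X_m,\mathcal{L}_m)$ for a suitable faithful character. Now apply Proposition \ref{P:global} and Lemma \ref{L:rodier}.
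\end{proof}

\section{Application to the growth of torsion and regulators}
Let $\Gamma'=G(\Q)\cap K'$, with $K'$ an arbitrary open subgroup of $K$. By strong approximation, $X_K=\Gamma\backslash\mathcal{D}$ and $\Gamma/\Gamma'=K/K'$. Put $\Lambda=\Z[K/K']$, so that $H^*(\Gamma',M)=H^*(\Gamma,M\otimes\Lambda)$. Since $\Gamma'\backslash\mathcal{D}$ is a closed oriented manifold of dimension $2d$, Poincar\'e duality allows us to work with cohomology throughout.

\subsection{Descent to finite level}
Choose a triangulation of $\Gamma\backslash\mathcal{D}$, with $n_j$ simplices of dimension $j$, and lift each simplex to $\mathcal{D}$. Then $H^*(\Gamma',M)$ is computed by a complex with terms
\[C^j=(M\otimes\Lambda)^{n_j}.\]
Its differentials $\partial$ are matrices over $\Z[\Gamma]$ which do not depend on $\Gamma'$.

Let $p$ be split. The projector $e_p$ of Lemma \ref{L:idempotent} acts on $\Lambda[1/p]$. It commutes with $K$, and it is self-adjoint for the pairing in which the cosets are orthonormal. Letting it act on the factor $\Lambda$, we obtain a decomposition of complexes
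\[C^\bullet[1/p]=e_pC^\bullet[1/p]\oplus(1-e_p)C^\bullet[1/p].\]

\begin{proposition}\label{P:finite}
The cohomology of $e_pC^\bullet[1/p]$ is concentrated in degree $d$ and is a free $\Z[1/p]$-module.
\end{proposition}
\begin{proof}
By the universal coefficient theorem, it suffices to show that $H^j(\Gamma,A)=0$ for all $j\neq d$ and $\ell\neq p$, where $A=M\otimes e_p\Lambda[1/p]\otimes\overline{\F}_\ell$. The action of $\Gamma$ on $M/\ell M$ extends to a smooth action of $K$, through its projection to $G(\Q_\ell)$. In particular $J_1\subset K_p$ acts trivially on $M/\ell M$, and $A$ is a smooth $K$-module. Put $\Pi^b=\varinjlim_{K''}H^b(X_{K''},\overline{\F}_\ell)$. The limit of the Hochschild--Serre spectral sequences reads
\[H^a(K,\Pi^b\otimes A)\Longrightarrow H^{a+b}(\Gamma,A).\]

Let $b<d$. By Theorem \ref{T:whittaker} and Proposition \ref{P:types}, the $J_1$-types of $\Pi^b$ have orbits in $\BB$. Those of $A$ have orbits outside $\BB=-\BB$. Hence $(\Pi^b\otimes A)^{J_1}=0$. Since $J_1$ is a normal pro-$p$ subgroup of $K$, it follows that $H^a(K,\Pi^b\otimes A)=0$ for all $a$. This proves the vanishing for $j<d$. The dual of $A$ has the same form, with the dual of $M$ in place of $M$. Poincar\'e duality therefore gives the vanishing for $j>d$.
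\end{proof}

\subsection{A determinant estimate}\label{S:det}
Fix a basis of $M$. Together with the cosets it gives a basis of $C^j$, which we declare orthonormal. The Laplacian $\Delta=\partial\partial^*+\partial^*\partial$ preserves $C^j$ and commutes with $e_p$. Its operator norm is at most a constant $B\geq1$ independent of $\Gamma'$, because $\Gamma$ acts on $\Lambda$ by isometries. Orthogonal projection identifies $H^j(\Gamma',M)/\tors$ with a lattice in the real vector space $\ker\Delta$. As in \cite{BV} 2.2, its covolume is the regulator $R^j(\Gamma',M)$. Put
\[\eps_p(\Gamma')=\frac{\dim(1-e_p)\Lambda_\Q}{\dim\Lambda_\Q}.\]
The next proposition is the usual determinant bound for torsion (cf.\ \cite{BV} section 2), applied to the small summand only.

\begin{proposition}\label{P:det}
Let $p\neq q$ be split primes and $\Gamma'\subset\Gamma$ any congruence subgroup. Then assertions (1)--(3) of Theorem \ref{T:main} hold with $\eps=\eps_p(\Gamma')+\eps_q(\Gamma')$.
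\end{proposition}
\begin{proof}
Fix $j$. The module $C'=(1-e_p)C^j[1/p]$ has rank $n_j\,\mathrm{rank}(M)\,\eps_p(\Gamma')[\Gamma:\Gamma']$. If $j\neq d$ and $\F$ has characteristic different from $p$, this rank bounds $\dim H^j(\Gamma',M\otimes\F)$, by Proposition \ref{P:finite}. In characteristic $p$ we use $q$ instead. This proves (2).

Let $D_p$ be the product of the non-zero eigenvalues of $\Delta$ on $C'_\Q$. Since $\Delta$ preserves $C^j$, its determinant on any stable rational subspace is an integer. So $D_p$ is a positive integer, and
\[\log D_p\leq n_j\,\mathrm{rank}(M)\,(\log B)\,\eps_p(\Gamma')[\Gamma:\Gamma'].\]

Let $S\subset C^j$ be the saturation of $\partial C^{j-1}$. The torsion of $H^j(\Gamma',M)$ is $S/\partial C^{j-1}$. The operator $\Delta$ is injective on $S$, and $\Delta S=\partial\partial^*S\subset\partial C^{j-1}$. By Proposition \ref{P:finite}, the prime-to-$p$ part of the torsion is a quotient of $S'/\Delta S'$, where $S'=(1-e_p)S[1/p]$. Its order therefore divides $D_p$. In the same way the order of the prime-to-$q$ part divides $D_q$. Hence the torsion has order at most $D_pD_q$, which proves (1).

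Now let $j\neq d$. Put $\mathcal{H}=C^j\cap\ker\Delta$, and let $\mathcal{H}^*\subset\ker\Delta$ be its dual lattice. The image of $H^j(\Gamma',M)$ lies between $\mathcal{H}$ and $\mathcal{H}^*$, so
\[|\log R^j(\Gamma',M)|\leq\tfrac12\log[\mathcal{H}^*:\mathcal{H}].\]
The module $C'$ is unimodular over $\Z[1/p]$, being an orthogonal summand of $C^j[1/p]$. By Proposition \ref{P:finite} it contains $\mathcal{H}[1/p]$ as a saturated submodule. Let $W$ be the orthogonal complement of $\mathcal{H}[1/p]$ in $C'$. By unimodularity, $C'$ projects onto the duals of both, and
\[(\mathcal{H}^*/\mathcal{H})[1/p]\simeq C'/(\mathcal{H}[1/p]\oplus W)\simeq W^*/W.\]
As $\Delta W^*=\Delta C'\subset W$, the order of this group divides $D_p$. Using $q$ as well, we get $[\mathcal{H}^*:\mathcal{H}]\leq D_pD_q$. This proves (3).
\end{proof}

\subsection{Arbitrary congruence subgroups}
It remains to estimate $\eps_p(\Gamma')$.

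\begin{proposition}\label{P:density}
Let $p$ be split and $a\geq1$.
\begin{enumerate}
\item If $\Gamma'\subset\Gamma(p^a)$, then $\eps_p(\Gamma')\leq\delta p^{1-a}$.
\item If $\Gamma'$ is $\Gamma_0(p^aq^b)$ or $\Gamma_1(p^aq^b)$, then $\eps_p(\Gamma')\leq\delta p^{(1-a)/\delta}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $X\in p\g_0$, let $\phi(X)$ be the proportion of points of $K/K'$ fixed by $\exp X$. Expand it in a finite Fourier series $\phi=\sum_\xi\mu(\xi)\xi$, with $\xi\in\g/p^{-1}\g_0$. By Theorem \ref{T:orbit}, each irreducible constituent $\sigma$ of $\Lambda_\C|_{J_1}$ contributes the mass $\dim\sigma/[K:K']$, spread evenly over $O_\sigma$. Hence $\mu$ is a probability measure and
\[\eps_p(\Gamma')=\mu(\BB).\]

(1) Every conjugate of $K'$ in $K$ is contained in $J_aK^p$. So $\phi$ is supported on $p^a\g_0$, and $\mu$ is invariant under translation by $p^{-a}\g_0/p^{-1}\g_0$. It is thus enough to bound the proportion of elements of $\BB$ in each coset of this subgroup. Such a coset consists of the classes $\xi_0+p^{-a}y$, with $\xi_0\in\g$ fixed and $y\in\g_0/p^{a-1}\g_0$. If one of them lies in $\BB$, then the class $y$ contains a zero of $Y\mapsto Q(\xi_0+p^{-a}Y)$. This is a non-zero polynomial of degree $\delta$. By Lemma \ref{L:count} the proportion is at most $\delta p^{1-a}$, whatever $\xi_0$ may be.

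(2) Here $K'\cap J_1=\exp(\mathfrak{l})$, where $\mathfrak{l}$ consists of the elements of $p\g_0$ which are upper triangular, respectively strictly upper triangular, modulo $p^a$. The function $\phi$ is the average of the indicator functions of the $J_0$-conjugates of $\mathfrak{l}$. As $\BB$ is $J_0$-stable, $\mu(\BB)$ is the proportion of elements of $\BB$ in the annihilator of any one conjugate. Take the lower triangular conjugate. Its annihilator is a subgroup of $p^{-a}\g_0/p^{-1}\g_0$ containing $p^{-a}E$, where $E$ has ones just below the diagonal in each factor and zeros elsewhere.

For $y\in\g_0$ and $t\in\Z_p$, the class of $p^{-a}(y+tE)$ can lie in $\BB$ only if $Q(y+tE)\equiv0$ modulo $p^{a-1}$. As a polynomial in $t$, $Q(y+tE)$ has degree $\delta$ and leading coefficient $Q(E)=\pm1$. So $t$ must be within distance $p^{(1-a)/\delta}$ of one of its $\delta$ roots. The set of such $t\in\Z_p$ has measure at most $\delta p^{(1-a)/\delta}$, and the bound follows on averaging over the annihilator.
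\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:main}]
The theorem follows from Propositions \ref{P:det} and \ref{P:density}. For the corollary, fix two split primes $p\neq q$. For every $a$, an exhausting sequence is eventually contained in $\Gamma(p^aq^a)$. Letting $a\to\infty$ gives all the assertions except the limit in degree $d$. That limit follows from the others, since the Euler characteristic of $H_*(\Gamma_n,M\otimes\F)$ is $\chi(\Gamma)\,\mathrm{rank}(M)\,[\Gamma:\Gamma_n]$.
\end{proof}

\end{document}
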